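\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Fil}{\operatorname{Fil}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Reductions of Galois representations of any dimension in the spectral halo}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a zig-zag law for trianguline representations of $G_{\Q_p}$ of any dimension $n$ and any slopes, with weights outside the centre of weight space. The inertial exponents of the reduction, viewed as points on a circle of length $p-1$, are explicit affine functions of the slopes, up to a total error less than $6n^2$. When some of the weights are close together, this holds for the corresponding sums of exponents. In particular, for crystabelline representations of generic wild type, the Weil--Deligne representation determines the reduction on inertia up to a list whose length is bounded in terms of $n$, whatever the Hodge--Tate weights and the Hodge filtration may be.
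\end{abstract}

\subjclass[2020]{Primary: 11F80}
\keywords{Reductions of Galois representations, trianguline representations, slopes, spectral halo.}
\maketitle

\section{Introduction}

Fix an odd prime $p$. The reduction problem asks for the mod $p$ reduction of a $p$-adic representation of $G_{\Q_p}$ in terms of the data attached to it by $p$-adic Hodge theory. In large weight, almost all explicit results on it concern dimension two. This paper treats representations of arbitrary dimension whose weights lie near the boundary of weight space, the region known as the spectral halo.

\subsection{Main Result}
Let $E$ be a finite extension of $\Q_p$, which we enlarge freely, and let $v$ be its valuation, with $v(p)=1$. For an $n$-dimensional $E$-linear representation $V$ of $G_{\Q_p}$, let $\bar V$ be the semisimplified reduction.

Let $\omega=\omega_1$ be the mod $p$ cyclotomic character and let $\omega_f$ be the fundamental character of level $f$. Given $\theta\in\Z_{(p)}$, write $\theta/(p-1)=a/(p^f-1)$ with $a\in\Z$, and put $\omega^\theta=\omega_f^a$. Every mod $p$ character of the inertia group $I_{\Q_p}$ has this form, for a $\theta$ which is unique modulo $(p-1)\Z$. Thus
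\[
\bar V|_{I_{\Q_p}}\simeq \omega^{\theta_1}\oplus\cdots\oplus\omega^{\theta_n}.
\]
We call the $\theta_j$ the \emph{exponents} of $\bar V$, and regard them as points on the circle $\RR/(p-1)\Z$. For $y\in\RR$, let $\|y\|$ be the distance from $y$ to $(p-1)\Z$.

We first describe some earlier work in these terms. Ghate's zig-zag conjecture predicts that, in exceptional weights, the reductions of two-dimensional crystalline representations are alternately irreducible and reducible as a certain valuation grows. The slopes $\frac12$, $1$ and $\frac32$ are treated in \cite{BG}, \cite{BGR} and \cite{GR}. For later work in dimension two, see \cite{G}, \cite{BGV} and \cite{GM}. In slope $\frac32$, Ghate and Rai obtain on inertia the sequence
\[
\ind(\omega_2^{4}),\qquad \omega^3\oplus\omega,\qquad \ind(\omega_2^{p+3}),\qquad \omega^2\oplus\omega^2 .
\]
Along it, one of the two exponents takes the values $\frac4{p+1}$, $1$, $1+\frac2{p+1}$, $2$. So the zig-zag can be read as a point moving forward on the circle. This reading makes sense in any dimension.

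Near the boundary of weight space, slopes in dimension two are known to be very regular \cite{BK}, \cite{LWX}. For $p\ge 11$, Liu, Truong, Xiao and Zhao \cite{LTXZ} determine the slopes of the trianguline lifts of a reducible and very generic two-dimensional residual representation; see \cite{W} for non-generic cases. An \cite{An} uses this to describe the components of wildly ramified crystabelline deformation rings. These are the results closest to ours. In dimension $n$, Ye \cite{Y} bounds the Newton polygon of $U_p$ for definite unitary groups. Bhatt, Gee and Kisin \cite{BGK} constrain the reduction of a crystalline representation in terms of its Hodge--Tate weights. Their constraint does not involve the slopes.

Now let $V$ be trianguline \cite{Co}, with parameters $\delta_1,\dots,\delta_n:\Q_p^\times\to E^\times$. This means that its $(\varphi,\Gamma)$-module over the Robba ring $\cR$ is a successive extension of the rank one modules $\cR(\delta_i)$. Put
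\[
c_i=\delta_i(1+p),\qquad \nu=\min_{i,j}\,v(c_i-c_j).
\]
We have $\nu>0$. Our only hypothesis is that $\nu<1$. Define
\[
x_i=\frac{p}{p-1}\cdot\frac{v(\delta_i(p))}{\nu},
\]
and choose $\kappa_i\in\Z$ with $\delta_i(a)=a^{\kappa_i}$ for $a\in\mu_{p-1}$. The condition $v(c_i-c_j)>\nu$ is an equivalence relation on $\{1,\dots,n\}$, and we call its classes \emph{blocks}. We say that the parameters are \emph{generic} if each block has one element. A subscript which is a set denotes a sum, so that $\theta_S=\sum_{j\in S}\theta_j$ and $x_b=\sum_{i\in b}x_i$. Finally, let
\[
C=\frac{p}{p-1}\cdot 2n(2n-1)\;<\;6n^2 .
\]

\begin{theorem}\label{main}
Let $V$ be a trianguline representation of $G_{\Q_p}$ of dimension $n$ with $\nu<1$. Then $\{1,\dots,n\}$ has a partition into sets $S_b$, indexed by the blocks $b$ and with $|S_b|=|b|$, such that the exponents of $\bar V$ satisfy
\[
\sum_b\big\|\theta_{S_b}-(\kappa_b-x_b)\big\|\le C .
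\]
In particular, if the parameters are generic, the exponents can be ordered so that
\[
\sum_{i=1}^n\big\|\theta_i-(\kappa_i-x_i)\big\|\le C .
\]
\end{theorem}

So, in the generic case, each exponent travels around the circle at constant speed as the corresponding slope grows, up to a bounded error. Nothing is assumed about the slopes, about the extension classes in the triangulation, or about $\bar V$.

For de Rham representations the Hodge--Tate weights cancel out of the formula. Suppose that $V$ becomes semistable over a subfield $K$ of $\Q_p(\mu_{p^\infty})$, finite over $\Q_p$. The covariant module $D_{\mathrm{st}}(V|_{G_K})$ is an $E$-vector space with commuting actions of $\varphi$ and $\Z_p^\times$. Let $(\alpha_i,\chi_i)$, for $1\le i\le n$, be their joint eigenvalues, and write $\chi_i(a)=a^{\tau_i}$ for $a\in\mu_{p-1}$.

\begin{cor}\label{corWD}
Let $p^m$ be the largest conductor of the characters $\chi_i/\chi_j$, and assume $m\ge2$. Then the conclusion of Theorem~\ref{main} holds with
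\[
\tau_i-p^{m-1}v(\alpha_i)\quad\text{in place of}\quad\kappa_i-x_i .
\]
Here $i$ and $j$ lie in the same block if and only if $\chi_i/\chi_j$ has conductor less than $p^m$.
\end{cor}

Given its determinant, there are $p^{n-1}$ possibilities for the restriction to inertia of a semisimple mod $p$ representation of dimension $n$. The theorem cuts this down to a number independent of $p$.

\begin{cor}\label{corlist}
Given generic parameters with $\nu<1$, there is an explicit list of at most $n!\,(24n^2)^n$ representations which contains $\bar V|_{I_{\Q_p}}$ for every $V$ with these parameters. In the setting of Corollary~\ref{corWD}, the list depends only on the $\chi_i$ and the $v(\alpha_i)$. It serves for all Hodge--Tate weights and all Hodge filtrations.
\end{cor}

Read in the other direction, the theorem restricts the slopes of the lifts of a given residual representation. An proves that, in the two-dimensional cases considered in \cite{An}, the slope is constant on each component of the deformation ring. The following holds in every dimension and for every residual representation.

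\begin{cor}\label{corcomp}
Let $p>12n^3$ and $m\ge2$. Let $\chi_1,\dots,\chi_n$ be finite order characters of $\Z_p^\times$ such that $\chi_i/\chi_j$ has conductor $p^m$ for all $i\ne j$. Consider the potentially crystalline lifting ring of any residual representation, for this inertial type and any Hodge--Tate weights. On each connected component of its rigid generic fibre, each slope $v(\alpha_i)$ varies by less than $12n^3/p^{m-1}$.
\end{cor}

Theorem~\ref{main} is not an exact formula. Some error is unavoidable in a statement of this shape, since the exponents take finitely many values and the $x_i$ do not, but we have not tried to find the best constant. The bound says nothing when $p$ is small compared with $n$. It concerns only the restriction to inertia, and it does not cover crystalline representations, for which $\nu\ge1$.

\subsection{Proof of Theorem~\ref{main}}
The proofs in \cite{BG}, \cite{BGR}, \cite{GR} and \cite{LTXZ} use the $p$-adic Local Langlands Correspondence for $\mathrm{GL}_2(\Q_p)$. We work directly with the $(\varphi,\Gamma)$-module $D$ of $V$.

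A lattice in $V$ gives $D$ a norm over each circle $v(T)=s$. As $s\to0$, the growth rates of this norm are given by the exponents of $\bar V$. On the other hand, between the circles $s$ and $s/p$, the norm on the $i$-th piece of the triangulation changes by the slope $v(\delta_i(p))$. We compare these two facts on one particular fundamental annulus for Frobenius, whose position is fixed by $\nu$. On that annulus the action of $\Gamma$ splits $D$ into blocks. The main point is that the denominators of this splitting have valuation $O(n\nu)$ all the way to both ends of the annulus. The annulus has width about $\nu$, so $\nu$ cancels when we pass to growth rates.

The outcome is the proposition below. For a Laurent series $a=\sum a_dz^d$, put $w_t(a)=\inf_d\,(v(a_d)+dt)$. By a \emph{partition} we always mean a family $(S_b)$ as in Theorem~\ref{main}.

\begin{prop}\label{key}
There are representatives $\theta_j\in\Z_{(p)}$ of the exponents of $\bar V$, and continuous functions $G_1,\dots,G_n$ on $[\nu/p,\nu]$, such that:
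\begin{enumerate}
\item[(1)] $G_i(\nu)-G_i(\nu/p)=v(\delta_i(p))$, and $G=\sum_iG_i$ is affine.
\end{enumerate}
Moreover, for each small $\epsilon>0$ there are $t_-<t_+$ in $(\nu/p,\nu)$, within $\epsilon$ of $\nu/p$ and $\nu$ respectively, and Laurent series $a_{b,S}$ converging for $t_-\le v(z)\le t_+$, with the properties below. Here $b$ runs over the blocks and $S$ over the subsets of $\{1,\dots,n\}$ with $|S|=|b|$.
\begin{enumerate}
\item[(2)] Only powers $z^d$ with $d\equiv-\kappa_b \pmod{p-1}$ occur in $a_{b,S}$.
\item[(3)] For $t=t_-$ and $t=t_+$,
\[
w_t(a_{b,S})\ \ge\ -t\theta_S-G_b(t)-|b|(2n-1)(\nu+\epsilon).
\]
\item[(4)] For each $t\in[t_-,t_+]$ there is a partition with
\[
\sum_bw_t(a_{b,S_b})\ \le\ -t(\theta_1+\dots+\theta_n)-G(t).
\]
\end{enumerate}
\end{prop}

Let us deduce Theorem~\ref{main}. Fix $\epsilon$, let $t_0$ be the midpoint of $[t_-,t_+]$, and take the partition given by (4) at $t_0$. The series $a_{b,S_b}$ are then nonzero. Let $\lambda_bz^{d_b}$ be a term of $a_{b,S_b}$ at which $w_{t_0}$ is attained. Let $\tilde G_b$ be the affine function which agrees with $G_b$ at $t_\pm$, and let $x_b(\epsilon)$ be its derivative. By (1), we have $\sum_b\tilde G_b=G$, and $x_b(\epsilon)\to x_b$ as $\epsilon\to0$. Put
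\[
\eta_b(t)=v(\lambda_b)+(d_b+\theta_{S_b})\,t+\tilde G_b(t).
\]
By (3), $\eta_b(t_\pm)\ge-|b|(2n-1)(\nu+\epsilon)$. By (4), $\sum_b\eta_b(t_0)\le0$. As $\eta_b$ is affine, $\eta_b(t_0)$ exceeds the smaller of $\eta_b(t_\pm)$ by $\frac12(t_+-t_-)|\eta_b'|$. Therefore
\[
\frac{t_+-t_-}{2}\sum_b\big|d_b+\theta_{S_b}+x_b(\epsilon)\big|\ \le\ n(2n-1)(\nu+\epsilon).
\]
By (2), the $b$-th summand is at least $\|\theta_{S_b}-\kappa_b+x_b(\epsilon)\|$. Let $\epsilon\to0$ along a sequence for which the partition is constant. Since $t_+-t_-\to\nu(p-1)/p$, the theorem follows. \qed

\medskip
The paper is arranged as follows. Section~\ref{basics} sets up the norms on $D$ and proves part (1) of Proposition~\ref{key}. Section~\ref{estimates} contains two elementary estimates. Section~\ref{splitting} splits $D$, defines the series $a_{b,S}$ and proves part (2). Parts (3) and (4) are proved in Sections~\ref{ends} and \ref{determinant}, and the corollaries in Section~\ref{cors}.

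\section{Basics}\label{basics}

\subsection{Laurent series}
Let $\cO$, $\varpi$ and $k$ be the ring of integers, a uniformizer and the residue field of $E$. For a compact interval $I\subset(0,1]$, let $\cR^I$ be the ring of Laurent series $f=\sum f_dT^d$ over $E$ which converge for $v(T)\in I$. For $s\in I$, the valuation $w_s(f)=\inf_d(v(f_d)+ds)$ is multiplicative. It is concave and continuous in $s$ if $f\neq0$, and affine in $s$ if $f$ is a unit. A series converges in $\cR^I$ if it converges for $w_s$ at the two ends of $I$. We write $\cR^s$ for $\cR^{[s,s]}$. If $s$ is irrational, a nonzero element of $\cR^s$ has a unique term of least valuation, so $\cR^s$ is a field.

The group $\Gamma=\Z_p^\times$ acts isometrically by $\sigma_a(T)=(1+T)^a-1$. Put $\gamma=\sigma_{1+p}$ and $\Delta=\mu_{p-1}$. The map $\varphi(T)=(1+T)^p-1$ sends $\cR^I$ to $\cR^{I/p}$, with $w_{s/p}(\varphi f)=w_s(f)$. We also use the coordinate
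\[
z=\frac1{p-1}\sum_{a\in\Delta}a^{-1}\sigma_a(T)\ \in\ T+T^2\Z_p[[T]].
\]
It satisfies $\sigma_a(z)=az$ for $a\in\Delta$. Expanding in $z$ rather than in $T$ does not change $w_s$.

The Robba ring $\cR$ consists of the series which converge for $0<v(T)\le s'$, for some $s'>0$. Let $\cO^\dagger$ be the subring of series with coefficients in $\cO$. It is a local ring, with maximal ideal $(\varpi)$ and residue field $k((T))$. If $f\in\cO^\dagger$ converges at $s'$, then $w_s(f)\ge(s/s')w_{s'}(f)$ for $s\le s'$. Hence
\begin{equation}\label{liminf}
\liminf_{s\to0}\,w_s(f)\ge v(\varpi)\qquad\text{for } f\in\varpi\cO^\dagger .
\end{equation}

\subsection{$(\varphi,\Gamma)$-modules}
We use the following two results.

The first is the theorem of Cherbonnier and Colmez \cite{CC}. To a stable lattice $L\subset V$ it attaches a free $\cO^\dagger$-module $D^\dagger(L)$ of rank $n$, with commuting semilinear actions of $\varphi$ and $\Gamma$, such that $\varphi$ takes bases to bases. Its reduction modulo $\varpi$ is Fontaine's $(\varphi,\Gamma)$-module of $L/\varpi L$. The module $D=\cR\otimes D^\dagger(L)$ is the $(\varphi,\Gamma)$-module of $V$ over $\cR$.

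The second is Berger's description of irreducible mod $p$ representations \cite[\S2.1]{Be10}. After enlarging $k$, each of them is an unramified twist of some $\ind(\omega_f^a)$. The $(\varphi,\Gamma)$-module of $\ind(\omega_f^a)$ has a basis $\bar e_0,\dots,\bar e_{f-1}$ in which
\[
\sigma(\bar e_j)=\Big(\frac{\omega(\sigma)T}{\sigma(T)}\Big)^{\vartheta_j}\bar e_j,\qquad
\varphi(\bar e_j)=\bar e_{j+1}\ \ (j<f-1),\qquad
\varphi(\bar e_{f-1})=\pm T^{-a(p-1)}\bar e_0 .
\]
Here $\sigma\in\Gamma$, and the numbers $\vartheta_j=ap^j(p-1)/(p^f-1)$ are the exponents of $\ind(\omega_f^a)$. An unramified twist multiplies $\varphi$ by a constant.

\begin{lemma}\label{basis}
After enlarging $E$, there are a lattice $L\subset V$, a basis $B_1,\dots,B_n$ of $D^\dagger(L)$ fixed by $\Delta$, a permutation $\pi$, and representatives $\theta_j\in\Z_{(p)}$ of the exponents of $\bar V$, such that $\theta_{\pi(j)}-p\theta_j\in(p-1)\Z$ and
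\[
\varphi(B_j)\equiv\lambda_jz^{\theta_{\pi(j)}-p\theta_j}B_{\pi(j)},\qquad \gamma(B_j)\equiv u_jB_j \pmod\varpi,
\]
with $\lambda_j\in\cO^\times$ and $u_j\in1+T\cO[[T]]$.
\end{lemma}

\begin{proof}
Start with any lattice, and with a basis adapted to a Jordan--H\"older filtration of its reduction. Rescaling this basis by suitable small fractional powers of $\varpi$ gives a lattice $L$ whose reduction is semisimple. We may assume that its summands are absolutely irreducible. In each summand, replace $\bar e_j$ by $(z/T)^{-\vartheta_j}\bar e_j$. The new vectors are fixed by $\Delta$, and they satisfy the stated formulas because $\varphi(z)\equiv z^p$. Lift them to $D^\dagger(L)$ and average over $\Delta$.
\end{proof}

\subsection{Norms on $D$}\label{norms}
The triangulation is a filtration $\Fil_1\subset\dots\subset\Fil_n=D$, stable under $\varphi$ and $\Gamma$, with
\[
\Fil_i/\Fil_{i-1}=\cR e_i,\qquad\varphi(e_i)=\delta_i(p)e_i,\qquad\sigma_a(e_i)=\delta_i(a)e_i .
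\]
A basis is \emph{adapted} if its $i$-th vector lies in $\Fil_i$ and lifts $e_i$. Fix an adapted basis $f_1,\dots,f_n$ of $D$.

Choose $s_1\in(0,1]$ such that the following matrices converge for $0<v(T)\le s_1$: those of $\varphi$ and $\gamma$ in the basis $(B_j)$, and the two transition matrices between $(B_j)$ and $(f_i)$. For $I\subset(0,s_1]$, put $D^I=\bigoplus_j\cR^IB_j=\bigoplus_i\cR^If_i$. This module inherits the filtration and the actions of $\gamma$ and $\Delta$. For $s\in I$, define
\[
w_s\Big(\sum_ja_jB_j\Big)=\min_j\big(w_s(a_j)-s\theta_j\big).
\]
A basis or a direct sum is \emph{orthogonal} if the valuation of each element is the minimum of the valuations of its components. We give the exterior powers of $D^I$ the induced valuations. The wedge products of an orthogonal basis then form an orthogonal basis, and their valuations are the sums of those of the factors.

\begin{lemma}\label{isometry}
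After decreasing $s_1$, we have $w_s(\gamma y)=w_s(y)$ and $w_{s/p}(\varphi y)=w_s(y)$ for all $s\le s_1$ and all $y$ in $D^s$ or in one of its exterior powers.
\end{lemma}

\begin{proof}
By \eqref{liminf}, the error terms in Lemma~\ref{basis} have valuation $w_s$ greater than $v(\varpi)/2$ when $s$ is small. The main terms have valuations $-ps\theta_j$ and $-s\theta_j$, which tend to $0$. So, for small $s$, both $(\varphi B_j)$ and $(\gamma B_j)$ are orthogonal bases with these valuations. The lemma follows from the same formulas for $\cR^s$.
\end{proof}

For $0<s\le s_1$, put
\[
g_i(s)=w_s(f_1\wedge\dots\wedge f_i)-w_s(f_1\wedge\dots\wedge f_{i-1}).
\]

\begin{lemma}\label{g}
\begin{enumerate}
\item[(i)] The functions $g_i$ are continuous, their sum is affine, and $g_i(s)-g_i(s/p)=v(\delta_i(p))$.
\item[(ii)] If $s$ is irrational, the subquotient valuation on $\cR^se_i$ is $ae_i\mapsto w_s(a)+g_i(s)$.
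\item[(iii)] If $s$ is irrational and $(y_i)$ is an adapted basis of $D^s$, then $w_s(\bigwedge_{i\in b}y_i)\le g_b(s)$ for every subset $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Continuity is clear. The sum is affine because $f_1\wedge\dots\wedge f_n$ is a unit times $B_1\wedge\dots\wedge B_n$. The last formula in (i) follows from Lemma~\ref{isometry}, since $\varphi$ multiplies $f_1\wedge\dots\wedge f_i$ by $\delta_1(p)\cdots\delta_i(p)$.

Let $s$ be irrational. Then $D^s$ is a vector space over a valued field, and it has an orthogonal basis. Gaussian elimination gives an orthogonal basis $(o_i)$ which is also adapted. We have $o_1\wedge\dots\wedge o_i=f_1\wedge\dots\wedge f_i$, so $w_s(o_i)=g_i(s)$. This proves (ii). The transition matrix between $(o_i)$ and $(y_i)$ is unitriangular. Hence $\bigwedge_{i\in b}o_i$ has coefficient $1$ in $\bigwedge_{i\in b}y_i$, which proves (iii).
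\end{proof}

For the rest of the proof, fix a power $q=p^h$ with $h\ge1$ and $\nu/q\le s_1$, and define
\[
G_i(t)=g_i(t/q).
\]
Part (1) of Proposition~\ref{key} is then Lemma~\ref{g}(i).

\section{Elementary Estimates}\label{estimates}

The first lemma is an explicit form of the usual estimates for $\gamma-1$ in the Tate--Sen method; compare \cite{CC} and \cite{BC}. It is used in each of the next three sections.

Suppose that $p^l\max I<1$. Define subspaces of $\cR^I$ by
\[
\cA_j^I=\varphi^j(\cR^{p^jI})\quad(0\le j\le l),\qquad
\cX_j^I=\sum_{a=1}^{p-1}(1+T)^{ap^j}\cA_{j+1}^I\quad(0\le j<l).
\]
They are stable under $\Gamma$.

\begin{lemma}\label{layers}
Each $f\in\cR^I$ can be written uniquely as
\[
f=f_\infty+\sum_{j=0}^{l-1}\sum_{a=1}^{p-1}(1+T)^{ap^j}f_{j,a},\qquad f_\infty\in\cA_l^I,\quad f_{j,a}\in\cA_{j+1}^I .
\]
For $s\in I$, let $w_s^{(l)}(f)$ be the least of $w_s(f_\infty)$ and the $w_s(f_{j,a})$. Then:
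\begin{enumerate}
\item[(i)] $w_s(f)-p^ls\le w_s^{(l)}(f)\le w_s(f)$.
\item[(ii)] $w_s((\gamma-1)f)\ge w_s(f)+\min(1,(p-1)p^ls)$ for $f\in\cA_l^I$.
\item[(iii)] The operator $\gamma-1$ is bijective on $\cX_j^I$, and $w_s^{(l)}((\gamma-1)f)=w_s^{(l)}(f)+p^{j+1}s$ for $f\in\cX_j^I$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $ps<1$, then $w_s(\varphi(T)/T^p-1)>0$. So the linear map $T^{i+pd}\mapsto T^i\varphi(T)^d$, for $0\le i<p$ and $d\in\Z$, differs from the identity by an operator of norm less than $1$. Hence $\cR^I=\bigoplus_{0\le i<p}T^i\cA_1^I$, and this sum is orthogonal for each $w_s$. Passing from the basis $T^i$ to the basis $(1+T)^a$ gives coefficients of valuation at least $w_s(f)-(p-1)s$. Repeat this inside $\cA_1^I\simeq\cR^{pI}$, and so on. We get the decomposition, with a total loss of at most $(p^l-1)s$. This proves (i).

We have $\gamma(T)/T-1=(1+T)\varphi(T)/T$, which has valuation $\min(1,(p-1)s)$. This gives (ii) for $l=0$, and we apply $\varphi^l$ to get the general case.

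For (iii), let $f\in\cA_{j+1}^I$ and $u=(1+\varphi^{j+1}(T))^a-1$. Then
\[
(\gamma-1)\big((1+T)^{ap^j}f\big)=(1+T)^{ap^j}\,u\,\big(f+(1+u^{-1})(\gamma-1)f\big).
\]
The element $u$ is a unit of $\cA_{j+1}^I$ with $w_s(u)=p^{j+1}s$. This is less than $\min(1,(p-1)p^{j+1}s)$, because $p$ is odd. By (ii), the operator $(1+u^{-1})(\gamma-1)$ on $\cA_{j+1}^I$ has norm less than $1$, and (iii) follows.
\end{proof}

The second lemma bounds the norm of a spectral projector, and is used in Section~\ref{ends}. It is a non-archimedean form of Perron's criterion for an exponential dichotomy.

Fix $r>0$. Let $Y$ be an $E$-vector space with a norm, written additively as $w$, and let $U$ be a linear operator with $w(Uy)\ge w(y)$. For a sequence $\mathbf y=(y_d)_{d\in\Z}$ in $Y$, put
\[
W(\mathbf y)=\inf_d\,(w(y_d)-dr),\qquad(\partial\mathbf y)_d=y_{d+1}-Uy_d .
\]
Note that $W(\partial\mathbf y)\ge W(\mathbf y)$. Call $\mathbf y$ \emph{bounded} if $W(\mathbf y)>-\infty$. For $\lambda\ge0$, say that $Y$ has \emph{loss at most} $\lambda$ if $W(\mathbf y)\ge W(\partial\mathbf y)-\lambda$ for all bounded $\mathbf y$. This property passes to finite orthogonal sums of $U$-stable subspaces.

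\begin{lemma}\label{loss}
\begin{enumerate}
\item[(i)] Suppose that $w(Uy)\ge w(y)+r_1$ for all $y$, where $r_1>r$, or that $w(Uy)\le w(y)+r_2$ for all $y$, where $r_2<r$. Then $Y$ has loss at most $r$.
\item[(ii)] Let $Y'\subset Y$ be closed and $U$-stable. If $Y'$ and $Y/Y'$ have loss at most $\lambda'$ and $\lambda''$, then $Y$ has loss at most $\lambda'+\lambda''$.
\item[(iii)] Suppose that $Y$ has loss at most $\lambda$, and that $Y=Y^+\oplus Y^-$, where both summands are $U$-stable and $U$ is bijective on $Y^-$. Suppose that $w(U^dy)-dr$ is bounded below for $d\ge0$ when $y\in Y^+$, and for $d<0$ when $y\in Y^-$. Then the projection $P$ onto $Y^+$ satisfies $w(Py)\ge w(y)+r-\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\mathbf y\ne0$ be bounded. The shifted sequence $(y_{d+1})$ has valuation $W(\mathbf y)+r$. The sequence $(Uy_d)$ has strictly larger valuation in the first case and strictly smaller valuation in the second. Either way, $W(\partial\mathbf y)\le W(\mathbf y)+r$.

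(ii) Let $\mathbf y$ be bounded and let $\mu<W(\partial\mathbf y)-\lambda''$. The image of $\mathbf y$ in $Y/Y'$ has a lift $\mathbf y''$ with $W(\mathbf y'')\ge\mu$. Then $\mathbf y'=\mathbf y-\mathbf y''$ is a bounded sequence in $Y'$ with $W(\partial\mathbf y')\ge\mu$. So $W(\mathbf y')\ge\mu-\lambda'$, and hence $W(\mathbf y)\ge\mu-\lambda'$.

(iii) Put $y_d=U^dPy$ for $d\ge0$, and $y_d=-U^d(y-Py)$ for $d<0$. This sequence is bounded. The sequence $\partial\mathbf y$ vanishes except at $d=-1$, where it equals $y$. Therefore $w(Py)\ge W(\mathbf y)\ge w(y)+r-\lambda$.
\end{proof}

\section{Splitting Lemmas}\label{splitting}

For a compact interval $I\subset(0,\nu/q)$, abbreviate
\[
\cA^I=\cA_h^I,\qquad\cX^I=\cX_0^I\oplus\dots\oplus\cX_{h-1}^I .
\]
Then $\cR^I=\cA^I\oplus\cX^I$ as $\cA^I$-modules. On $\cR^Ie_j$, the operator $\gamma-c_i$ acts on the coefficient of $e_j$ by
\[
U_{ij}=c_j\big((\gamma-1)-(c_i/c_j-1)\big).
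\]
The $c_j$ are units, and $v(c_i/c_j-1)\ge\nu>qs$ for $s\in I$. So Lemma~\ref{layers}(iii) gives, for all $i$ and $j$:
\begin{equation}\label{onX}
U_{ij}\text{ is bijective on }\cX^I,\quad\text{and}\quad w_s^{(h)}(U_{ij}f)\le w_s^{(h)}(f)+\nu\ \text{ for }f\in\cX^I .
\end{equation}

The first lemma descends $D^I$ to $\cA^I$. Because $D$ is triangular, we do not need the matrix of $\gamma$ to be close to the identity, as one does in the usual Tate--Sen argument.

\begin{lemma}\label{descent}
Let $I\subset(0,\nu/q)$. There is a unique $\gamma$-stable $\cA^I$-submodule $M^I\subset D^I$ which is spanned by an adapted basis. It is stable under $\Delta$ and compatible with shrinking $I$. If $qI\subset(0,s_1]$, then $M^I=\varphi^h(D^{qI})$.
\end{lemma}

\begin{proof}
Suppose that the first $i-1$ basis vectors have been chosen, with $\gamma$-stable span $M_{i-1}$. Then $\Fil_{i-1}=M_{i-1}\oplus\cX^IM_{i-1}$, and both summands are $\gamma$-stable. On the second summand, $\gamma-c_i$ is triangular with diagonal entries $U_{ij}$, so it is bijective by \eqref{onX}. Now $(\gamma-c_i)f_i\in\Fil_{i-1}$. Hence there is a unique $y\in\cX^IM_{i-1}$ with $(\gamma-c_i)(f_i+y)\in M_{i-1}$. So the $i$-th basis vector exists and is unique modulo $M_{i-1}$.

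The other assertions follow from uniqueness. For $a\in\Delta$, applying $\delta_i(a)^{-1}\sigma_a$ to the $i$-th vector gives another adapted basis with $\gamma$-stable span. If $qI\subset(0,s_1]$, the vectors $\delta_i(p)^{-h}\varphi^h(f_i)$ form an adapted basis whose span is $\varphi^h(D^{qI})$.
\end{proof}

Let $\Pi:D^I\to M^I$ be the projection with kernel $\cX^IM^I$. It commutes with $\Delta$ and with shrinking $I$.

We now choose the annulus. Let $\epsilon>0$ be so small that $\nu+\epsilon$ is less than $1$, less than $(p-1)(\nu-\epsilon)$, and less than $v(c_i-c_j)$ whenever $i$ and $j$ lie in the same block. Choose irrational numbers $s_\pm$ with
\[
\nu<pqs_-<\nu+\epsilon,\qquad\nu-\epsilon<qs_+<\nu .
\]
Then $s_-<s_+$. Put $J=[s_-,s_+]$, $t_\pm=qs_\pm$ and $r_1=pqs_-$.

We use different auxiliary valuations at the two ends. Let $w_s'=w_s^{(h)}$ for $s=s_+$, and $w_s'=w_s^{(h+1)}$ for $s=s_-$. The latter is defined on $\cR^{s_-}$ because $r_1<1$. In both cases the sum $\cR^s=\cA^s\oplus\cX^s$ is orthogonal for $w_s'$, and $w_s'=w_s^{(h)}$ on $\cX^s$. By Lemma~\ref{layers}(i),
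\begin{equation}\label{distort}
w_s-(\nu+\epsilon)\le w_s'\le w_s .
\end{equation}
We also have
\begin{equation}\label{small}
w_s'((\gamma-1)f)\ge w_s'(f)+r_1\qquad\text{for }f\in\cA^s,\ s=s_\pm .
\end{equation}
At $s_+$ this follows from Lemma~\ref{layers}(ii) and the choice of $\epsilon$. At $s_-$ it follows from Lemma~\ref{layers}(ii) and (iii), applied to $\cA^s=\cA_{h+1}^s\oplus\cX_h^s$.

Since $\nu<r_1<\nu+\epsilon$, the estimate \eqref{small} gives the following, for $f\in\cA^s$ and $s=s_\pm$:
\begin{align}
w_s'(U_{ij}f)&\ge w_s'(f)+r_1&&\text{if $i$ and $j$ lie in the same block,}\label{same}\\
w_s'(U_{ij}f)&=w_s'(f)+\nu&&\text{otherwise.}\label{different}
\end{align}
In the second case the series $\sum_{d\ge0}(c_i/c_j-1)^{-d}(\gamma-1)^df$ converges at both ends of $J$. So $U_{ij}$ is then bijective on $\cA^{s_-}$, on $\cA^{s_+}$ and on $\cA^J$.

\begin{lemma}\label{split}
The module $M^J$ is spanned by an adapted basis $y_1,\dots,y_n$ with $\sigma_a(y_i)=a^{\kappa_i}y_i$ for $a\in\Delta$, such that $M_b=\bigoplus_{i\in b}\cA^Jy_i$ is $\gamma$-stable for each block $b$.
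\end{lemma}

\begin{proof}
Suppose that $y_1,\dots,y_{i-1}$ have been chosen. Let $M'$ be the span of those whose index is in the block of $i$, and let $M''$ be the span of the others. Both are stable under $\gamma$ and $\Delta$. By the preceding remark, $\gamma-c_i$ is bijective on $M''$. So a lift $y\in M^J\cap\Fil_i$ of $e_i$ can be corrected by an element of $M''$ to achieve $(\gamma-c_i)y\in M'$. Take $y_i=\frac1{p-1}\sum_{a\in\Delta}a^{-\kappa_i}\sigma_a(y)$.
\end{proof}

Thus $D^J=\bigoplus_bM_b\oplus\cX^JM^J$. Let $\Pi_b$ be the projection onto $M_b$. It commutes with $\Delta$, and $\sum_b\Pi_b=\Pi$.

By Lemma~\ref{basis}, the vector $\varphi^h(B_j)$ is congruent modulo $\varpi$ to a vector of the form
\[
\beta_j=\lambda_j'\,z^{\theta_{\pi^h(j)}-q\theta_j}B_{\pi^h(j)},\qquad\lambda_j'\in\cO^\times .
\]
The power of $z$ is an integer divisible by $p-1$, so $\beta_j$ is fixed by $\Delta$. For all $s\le s_1$ we have
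\begin{equation}\label{beta}
w_s(\beta_j)=-qs\theta_j .
\end{equation}
For a block $b$ and a set $S$ with $|S|=|b|$, define $a_{b,S}\in\cR^{[t_-,t_+]}$ by
\begin{equation}\label{defa}
\bigwedge_{j\in S}\Pi_b(\beta_j)=\varphi^h(a_{b,S})\cdot\bigwedge_{i\in b}y_i .
\end{equation}
The left side is fixed by $\Delta$. Hence $\sigma_a(a_{b,S})=a^{-\kappa_b}a_{b,S}$ for $a\in\Delta$. On expanding $a_{b,S}$ in the coordinate $z$, we obtain part (2) of Proposition~\ref{key}.

\section{Behaviour at the Ends of the Annulus}\label{ends}

In this section $s$ is $s_-$ or $s_+$. Using the basis $(y_i)$, we extend $\Pi_b$ to $D^s$.

\begin{prop}\label{projector}
For all $y\in D^s$, we have $w_s(\Pi_by)\ge w_s(y)-(2n-1)(\nu+\epsilon)$.
\end{prop}

\begin{proof}
Fix $i\in b$ and choose $r$ with $\nu<r<r_1$. We apply Lemma~\ref{loss} to $Y=D^s$, $w=w_s$ and $U=\gamma-c_i$. By Lemma~\ref{isometry}, $w_s(Uy)\ge w_s(y)$. This is all that we need to know about the size of the extension classes in the triangulation.

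Consider first the graded piece $\cR^se_j$, on which $U$ acts by $U_{ij}$. For the valuation $w_s'$, each of $\cA^s$ and $\cX^s$ satisfies one of the hypotheses of Lemma~\ref{loss}(i), by \eqref{onX}, \eqref{same} and \eqref{different}. So $\cR^s$ has loss at most $r$ for $w_s'$. By \eqref{distort}, it has loss at most $r+\nu+\epsilon$ for $w_s$. By Lemma~\ref{g}(ii), the subquotient valuation differs from $w_s$ by a constant, which does not affect the loss. Lemma~\ref{loss}(ii) now shows that $D^s$ has loss at most $n(r+\nu+\epsilon)$.

Next let
\[
Y^+=\bigoplus_{j\in b}\cA^sy_j,\qquad
Y^-=\bigoplus_{j\notin b}\cA^sy_j\ \oplus\ \bigoplus_{j=1}^n\cX^sy_j
\]
be the image and kernel of $\Pi_b$. On each of them $U$ is a triangular matrix of bounded operators. By \eqref{same}, the diagonal entries on $Y^+$ raise $w_s'$ by at least $r_1$. By \eqref{onX} and \eqref{different}, the diagonal entries on $Y^-$ are bijective, and their inverses lower $w_s'$ by at most $\nu$. In the expansion of a power of a triangular matrix, each term has a bounded number of off-diagonal factors. Hence, for each fixed $y$ and for $d\ge0$,
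\[
w_s(U^dy)\ge dr_1-O(1)\quad(y\in Y^+),\qquad
w_s(U^{-d}y)\ge-d\nu-O(1)\quad(y\in Y^-).
\]
The implied constants depend on $y$ and on the basis $(y_j)$, but Lemma~\ref{loss}(iii) only needs them to be finite. Since $\nu<r<r_1$, it gives
\[
w_s(\Pi_by)\ge w_s(y)+r-n(r+\nu+\epsilon)\ge w_s(y)-(2n-1)(\nu+\epsilon).\qedhere
\]
\end{proof}

By Proposition~\ref{projector} and \eqref{beta}, the left side of \eqref{defa} has valuation at least
\[
-qs\theta_S-|b|(2n-1)(\nu+\epsilon).
\]
By Lemma~\ref{g}(iii), the right side has valuation at most $w_{qs}(a_{b,S})+g_b(s)$. With $t=qs$, this proves part (3) of Proposition~\ref{key}.

\section{Behaviour of the Determinant}\label{determinant}

It remains to show that the series $a_{b,S}$ are not all small. Put
\[
F=\Pi(\beta_1)\wedge\dots\wedge\Pi(\beta_n).
\]
By Lemma~\ref{descent}, $F$ is defined compatibly on all compact intervals in $(0,\nu/q)$. So $F$ is $B_1\wedge\dots\wedge B_n$ times a single Laurent series, which converges for $0<v(T)<\nu/q$. This lets us estimate $F$ on $J$ by computing it near $s=0$.

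\begin{prop}\label{det}
For $0<s<\nu/q$, we have $w_s(F)\le-qs(\theta_1+\dots+\theta_n)$.
\end{prop}

\begin{proof}
The function $s\mapsto w_s(F)$ is concave. So it is enough to prove equality for all small $s$.

The vectors $\varphi^h(B_l)$ form a basis of $D^\dagger(L)$, and $\beta_j\equiv\varphi^h(B_j)$ modulo $\varpi$. So we may write
\[
\beta_j=\varphi^h(B_j)+\sum_lu_{jl}\,\varphi^h(B_l),\qquad u_{jl}\in\varpi\cO^\dagger .
\]
Let $s$ be so small that $qs\le s_1$ and the $u_{jl}$ lie in $\cR^s$. By Lemma~\ref{descent}, the $\varphi^h(B_l)$ form an $\cA^s$-basis of $M^s$. Therefore
\[
\Pi(\beta_j)=\varphi^h(B_j)+\sum_lu_{jl}'\,\varphi^h(B_l),
\]
where $u_{jl}'$ is the component of $u_{jl}$ in $\cA^s$. By Lemma~\ref{layers}(i) and \eqref{liminf}, we have $w_s(u_{jl}')\ge w_s(u_{jl})-qs>0$ for small $s$. For such $s$, Lemma~\ref{isometry} gives
\[
w_s(F)=w_s\big(\varphi^h(B_1\wedge\dots\wedge B_n)\big)=-qs(\theta_1+\dots+\theta_n).\qedhere
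\]
\end{proof}

On $J$ we have $\Pi=\sum_b\Pi_b$, and $M_b$ has rank $|b|$. Expanding $F$ and using \eqref{defa}, we get
\[
F=\Big(\sum_{(S_b)}\pm\prod_b\varphi^h(a_{b,S_b})\Big)\,y_1\wedge\dots\wedge y_n ,
\]
where the sum is over all partitions. The basis $(y_i)$ is adapted, so $y_1\wedge\dots\wedge y_n=f_1\wedge\dots\wedge f_n$, which has valuation $G(qs)$. For each $s\in J$, some term of the sum has valuation at most that of the whole sum. With $t=qs$, Proposition~\ref{det} now gives part (4). This completes the proofs of Proposition~\ref{key} and Theorem~\ref{main}.

\section{Proofs of the Corollaries}\label{cors}

\begin{proof}[Proof of Corollary~\ref{corWD}]
After enlarging $E$, choose a full flag in $D_{\mathrm{st}}(V|_{G_K})$ which is stable under $\varphi$, the monodromy operator and $\Z_p^\times$. Number the pairs $(\alpha_i,\chi_i)$ accordingly. Let $k_i\in\Z$ be the jump of the filtration induced on the $i$-th graded piece. Berger's exact functor from filtered modules to $(\varphi,\Gamma)$-modules \cite{Be08} turns this flag into a triangulation of $D$; compare \cite[\S2.4]{BCh}. Its parameters are given by
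\[
\delta_i(p)=\alpha_ip^{-k_i},\qquad\delta_i(a)=\chi_i(a)a^{-k_i}\quad(a\in\Z_p^\times).
\]
Thus $c_i\equiv\chi_i(1+p)$ modulo $p$. If $\chi_i/\chi_j$ has conductor $p^m$, its value at $1+p$ is a primitive $p^{m-1}$-th root of unity. Otherwise this value is a root of unity of smaller order. Hence
\[
\nu=\frac1{(p-1)p^{m-2}}<1,
\]
and the blocks are as stated. We may take $\kappa_i=\tau_i-k_i$, and we have $x_i=p^{m-1}(v(\alpha_i)-k_i)$. So
\[
\kappa_i-x_i=\tau_i-p^{m-1}v(\alpha_i)+(p^{m-1}-1)k_i .
\]
The last term is divisible by $p-1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corlist}]
Fix real representatives $\xi_i$ of $\kappa_i-x_i$ modulo $p-1$. By Theorem~\ref{main}, the exponents have representatives $\theta_i$ with $|\theta_i-\xi_i|\le C$. The characters in $\bar V|_{I_{\Q_p}}$ are permuted by the $p$-th power map. So there is a permutation $\pi$ for which the numbers
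\[
\mu_i=\frac{p\theta_i-\theta_{\pi(i)}}{p-1}
\]
are integers. Each $\mu_i$ lies within $C(p+1)/(p-1)\le2C$ of $(p\xi_i-\xi_{\pi(i)})/(p-1)$. This leaves at most $4C+1\le24n^2$ choices for it. The pair $(\pi,\mu)$ determines the $\theta_i$, since $p$ is not an eigenvalue of a permutation matrix. The last assertions follow from Corollary~\ref{corWD}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corcomp}]
Over the generic fibre of the lifting ring, the filtered modules form a family \cite[\S\S2.5--2.7]{K}. The $\chi_i$ are distinct, so $\alpha_i$ is the eigenvalue of $\varphi$ on a line bundle, and is an invertible analytic function. On a connected component, the closure of the set of values of $p^{m-1}v(\alpha_i)$ is therefore an interval.

The exponents $\theta_j$ are the same at all points. By Corollary~\ref{corWD}, the image of this interval in $\RR/(p-1)\Z$ lies in the union of the $n$ closed arcs of length $2C$ centred at the points $\tau_i-\theta_j$. Their total length is $2nC<12n^3\le p-1$, so they do not cover the circle. Hence the interval has length at most $2nC$.
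\end{proof}

\begin{thebibliography}{LTXZ}

\bibitem[An]{An} J. An, \emph{Irreducible components of crystabelline deformation rings: the wildly ramified case}, arXiv:2610.16225.

\bibitem[BCh]{BCh} J. Bella\"iche and G. Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque 324 (2009).

\bibitem[Be08]{Be08} L. Berger, \emph{\'Equations diff\'erentielles $p$-adiques et $(\varphi,N)$-modules filtr\'es}, Ast\'erisque 319 (2008).

\bibitem[Be10]{Be10} L. Berger, \emph{On some modular representations of the Borel subgroup of $\mathrm{GL}_2(\Q_p)$}, Compos. Math. 146 (2010).

\bibitem[BC]{BC} L. Berger and P. Colmez, \emph{Familles de repr\'esentations de de Rham et monodromie $p$-adique}, Ast\'erisque 319 (2008).

\bibitem[BGK]{BGK} B. Bhatt, T. Gee and M. Kisin, \emph{Reduction modulo $p$ of crystalline Galois representations via $\mu_p$-equivariance}, arXiv:2607.08660.

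\bibitem[BGR]{BGR} S. Bhattacharya, E. Ghate and S. Rozensztajn, \emph{Reductions of Galois representations of slope $1$}, J. Algebra 508 (2018).

\bibitem[BGV]{BGV} S. Bhattacharya, E. Ghate and R. Vangala, \emph{Reductions of crystalline representations of fractional slope $<p-1$}, arXiv:2607.00930.

\bibitem[BG]{BG} K. Buzzard and T. Gee, \emph{Explicit reduction modulo $p$ of certain $2$-dimensional crystalline representations, II}, Bull. Lond. Math. Soc. 45 (2013).

\bibitem[BK]{BK} K. Buzzard and L. Kilford, \emph{The $2$-adic eigencurve at the boundary of weight space}, Compos. Math. 141 (2005).

\bibitem[CC]{CC} F. Cherbonnier and P. Colmez, \emph{Repr\'esentations $p$-adiques surconvergentes}, Invent. Math. 133 (1998).

\bibitem[Co]{Co} P. Colmez, \emph{Repr\'esentations triangulines de dimension $2$}, Ast\'erisque 319 (2008).

\bibitem[G]{G} E. Ghate, \emph{Zig-zag for Galois representations}, arXiv:2211.12114.

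\bibitem[GM]{GM} E. Ghate and S. Majumder, \emph{Reductions of Galois representations of slope $2$}, arXiv:2610.19293.

\bibitem[GR]{GR} E. Ghate and V. Rai, \emph{Reductions of Galois representations of slope $\frac32$}, arXiv:1901.01728.

\bibitem[K]{K} M. Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21 (2008).

\bibitem[LTXZ]{LTXZ} R. Liu, N. X. Truong, L. Xiao and B. Zhao, \emph{Slopes of modular forms and geometry of eigencurves}, arXiv:2302.07697.

\bibitem[LWX]{LWX} R. Liu, D. Wan and L. Xiao, \emph{The eigencurve over the boundary of weight space}, Duke Math. J. 166 (2017).

\bibitem[W]{W} L. Wang, \emph{The local and global ghost theorems in the non-generic case}, arXiv:2609.16714.

\bibitem[Y]{Y} L. Ye, \emph{Slopes in eigenvarieties for definite unitary groups}, Compos. Math. 160 (2024).

\end{thebibliography}

\end{document}
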